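\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thrm]{Remark}
\newtheorem{exm}[thrm]{Example}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Crit}{\operatorname{Crit}}

\begin{document}

\title[Barcodes and the Courant--Herrmann problem]{Persistence barcodes, the Courant--Herrmann conjecture and Hilbert's sixteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact Riemannian surface, for large $k$, a linear combination of the first $k$ Laplace eigenfunctions has fewer than $k$ nodal domains in which its modulus exceeds $k^{-1/50}$ times its root mean square. This is asymptotically sharp. In all dimensions we obtain Weyl laws for the largest barcodes of such combinations and for the largest averaged Betti numbers of their level sets. The constants are independent of the manifold. For the Betti numbers they are, up to a factor $n!$, the asymptotic constants of Hilbert's sixteenth problem.
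\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Linear combinations of Laplace--Beltrami eigenfunctions}
A guiding principle of spectral geometry says that sums of eigenfunctions with eigenvalues at most $\lambda$ resemble polynomials of degree about $\sqrt\lambda$. We show that for the extremal topology of level sets this resemblance becomes an asymptotic equality, as soon as very small oscillations are disregarded.

Throughout, a manifold is a smooth compact connected Riemannian manifold of dimension $n\ge 2$. It may have a smooth boundary, on which we impose the Dirichlet condition. Fix an orthogonal basis $\varphi_1,\varphi_2,\dots$ of real eigenfunctions of the Laplacian $\Delta$ on $M$, with eigenvalues $\lambda_1\le\lambda_2\le\dots$, and set
\[
\|f\|^2=\frac1{\Vol M}\int_M f^2,\qquad
\E_k(M)=\{f\in\operatorname{span}(\varphi_1,\dots,\varphi_k):\|f\|\le1\}.
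\]
The set $\E_k(M)$ is unchanged if the metric is multiplied by a constant.

The nodal domains of $f$ are the components of $\{f\neq0\}$. By Courant's theorem $\varphi_k$ has at most $k$ of them. A footnote in \cite{CH} claims the same for all $f\in\E_k(M)$, a statement now called the Courant--Herrmann conjecture. Arnold \cite{Ar1,Ar2} noticed that on the round $\R P^n$ it would bound the number of components of a real algebraic hypersurface, which is the subject of Hilbert's sixteenth problem. For $n=2$ the resulting bound is correct, while for $n=3$ it was disproved by Viro \cite{Vi}. The conjecture fails on surfaces as well \cite{BH}, and it fails badly: Buhovsky, Logunov and Sodin \cite{BLS} found a metric on the torus for which a combination of two eigenfunctions has infinitely many nodal domains. See also \cite{BCH,Ko}.

Positive results concern \emph{deep} nodal domains. Let $m(f,\delta)$ be the number of nodal domains $U$ with $\sup_U|f|>\delta$, and write $m=m^++m^-$ according to the sign of $f$ in $U$. L.~Polterovich and Sodin \cite{PS} proved that $m(f,\delta)\le C(M,\delta)\,k$ for $f\in\E_k(M)$ on surfaces. I.~Polterovich, L.~Polterovich and Stojisavljevi\'c \cite{PPS} brought persistence barcodes into the subject. They showed that the barcode of such a function has total length $O(k)$, and conjectured bounds of the same order in all dimensions. Bounds $O(k)$ for the total length, for the number of bars longer than $\delta$ and for $m(f,\delta)$ were then obtained in all dimensions in \cite{BPPPSS}; see \cite{SS} for a recent account and for sub-Riemannian analogues. In these results the coefficient of $k$ depends on the manifold, and for the two counts it tends to infinity as $\delta\to0$.

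We determine the optimal coefficients in the regime of small $\delta$. They are finite and depend on the dimension only. For nodal domains on surfaces the coefficient is $1$, and the Courant--Herrmann inequality itself holds for deep nodal domains when $k$ is large (Corollary \ref{cor:CH}). In higher dimensions Arnold's observation has a converse: real algebraic hypersurfaces give the exact answer on every manifold (Theorem \ref{thm:weyl}). We also turn the length estimate of \cite{PPS} into an asymptotic formula (Theorem \ref{thm:length}).

\subsection{Barcodes and counting functions}
Homology is taken with coefficients in $\Z/2$. We write $b_r(X)$ for the Betti numbers of $X$ and $b(X)$ for their sum. Let $f$ be a continuous function on a compact polyhedron $X$. The spaces $V_t=H_r(\{f\le t\})$ and the maps induced by inclusions form a persistence module. It is described by a multiset of intervals, the \emph{bars} of degree $r$; see \cite{CSGO}. We record a bar by its endpoints $a<b\le+\infty$. For $s<t$,
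\begin{equation}\label{eq:rank}
\#\{\text{bars}:a<s,\ t<b\}\le\operatorname{rank}(V_s\to V_t)\le\#\{\text{bars}:a\le s,\ t\le b\}.
\end{equation}
The bars of all degrees make up the \emph{barcode} of $f$. Exactly $b(X)$ of them are infinite, and finitely many are longer than any given positive number. For a Morse function on a closed manifold, the finite endpoints of bars correspond bijectively to the critical points, and the bars of degree $0$ to the local minima.

\begin{defn}
For $\delta\ge0$ let $\N_\delta(f)$ be the number of bars of length greater than $\delta$. For $s\le t$ let $\rho_r(f;s,t)$ be the number of bars of degree $r$ with $a<s$ and $t<b$. We call each of the functionals $\nu=\N_\delta$ and $\nu=\rho_r(\,\cdot\,;s,t)$ a \emph{counting function}. For $\eta>0$ we put $\nu^\eta=\N_{\delta+2\eta}$ and $\nu^\eta=\rho_r(\,\cdot\,;s-\eta,t+\eta)$, respectively.
\end{defn}

The stability theorem for barcodes \cite{CSGO,BL} implies
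\begin{equation}\label{eq:stab}
\nu^\eta(f_1)\le\nu(f_2)\qquad\text{if }|f_1-f_2|_{C^0}\le\eta.
\end{equation}
Since $m^\pm(f,\delta)$ is the rank of $H_0(\{\pm f>\delta\})\to H_0(\{\pm f>0\})$, we get from \eqref{eq:rank}
\begin{equation}\label{eq:deep}
\rho_0(\mp f;-\delta,0)\le m^\pm(f,\delta)\le\rho_0(\mp f;-\delta,-\delta/8).
\end{equation}
Two further functionals will be studied. The first is the total length $\Phi(f)$ of the finite bars. The second, defined for smooth $f$, is the mean Betti number of the level sets close to the nodal set,
\[
\beta_r(f,\delta)=\frac1{2\delta}\int_{-\delta}^{\delta}b_r(f^{-1}(t))\,dt.
\]
For $r=0$ the integrand is the Banach indicatrix, which plays a central role in \cite{PS,PPS}.

\subsection{The constants of Hilbert's sixteenth problem}\label{sub:hilbert}
Call a real homogeneous polynomial $P$ in $n+1$ variables \emph{nonsingular} if $dP\ne0$ at its zeros in $\R^{n+1}\setminus\{0\}$. For even $d$, let $h_r(d)$ and $h^+(d)$ be the maxima of $b_r(\{P=0\})$ and $b_0(\{P>0\})$ over nonsingular $P$ of degree $d$, the sets being taken in $\R P^n$. Both are $O(d^n)$ by \cite{Mi}. Put
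\[
\zeta_{r,n}=\limsup_{d\to\infty}\frac{h_r(d)}{d^n},\qquad \zeta^+_n=\limsup_{d\to\infty}\frac{h^+(d)}{d^n}.
\]
Bihan \cite{Bi} proved that the first upper limit is a limit. Harnack's theorem gives $\zeta_{0,2}=1/2$. The inequalities of Harnack and Petrovsky give $\zeta_2^+\le7/16$, and Brugall\'e \cite{Br} showed that equality holds. In dimension three it is known that $3/8\le\zeta_{0,3}\le5/12$ and $3/4\le\zeta_{1,3}\le5/6$, see \cite{Bi,Br}.

\subsection{Main results}
Put $\gamma=1/(5n)$. Unless stated otherwise, $C$ denotes constants that depend only on the manifolds involved and on the exponent $A$ below. We begin with surfaces.

\begin{thrm}\label{thm:surf}
There is an absolute constant $c>0$ with the following property. Let $M$ be a surface and $A>0$. Then for all $k$, all $f\in\E_k(M)$ and all $k^{-A}\le\delta\le1$,
\[
m(f,\delta)\le(1-c\delta^4)\,k+Ck^{9/10}.
\]
\end{thrm}

For $\delta=k^{-1/50}$ the negative term outweighs the remainder.

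\begin{cor}\label{cor:CH}
For every surface $M$ there is $k_0$ such that $m(f,k^{-1/50})<k$ for all $k\ge k_0$ and all $f\in\E_k(M)$.
\end{cor}

In particular this applies to smooth bounded planar domains. For fixed $\delta$, Theorem \ref{thm:surf} improves Courant's bound by a definite factor, as Pleijel's theorem \cite{Pl} does for single eigenfunctions. The next example indicates why this factor has to tend to $1$ as $\delta\to0$.

\begin{exm}
On $\T^2=\R^2/2\pi\Z^2$ take $f=\prod_i\cos(\langle v_i,x\rangle+\alpha_i)$, with two or more pairwise non-parallel $v_i\in\Z^2$ and generic phases. Its nodal lines cross at $\sum_{i<j}4|\det(v_i,v_j)|$ points, and by Euler's formula there are as many nodal domains. This number is the area of the polygon $\sum_i[-v_i,v_i]$, which contains all frequencies of $f$. Such polygons can fill almost all of a large disc, and the area of that disc is asymptotic to the relevant index $k$.
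\end{exm}

For the whole barcode there is an estimate in every dimension.

\begin{thrm}\label{thm:bars}
There is $c_n>0$, depending only on $n$, such that for every $n$-dimensional $M$, every $A>0$, all $f\in\E_k(M)$ and all $k^{-A}\le\delta\le1$,
\[
\N_\delta(f)\le\frac{n!}2\bigl(1-c_n\delta^{\frac4{n-1}}\bigr)\,k+Ck^{1-\gamma}.
\]
\end{thrm}

The following Weyl laws show that the constants $1$ and $n!/2$ are optimal, and they identify the constants for level sets.

\begin{thrm}\label{thm:weyl}
Let $M$ have dimension $n$. Let $\delta_k\to0$, with $\delta_k\ge k^{-A}$ for some $A>0$. Then, with suprema taken over $f\in\E_k(M)$,
\begin{align}
\lim_{k\to\infty}k^{-1}\sup\N_{\delta_k}(f)&=n!/2,\label{eq:W1}\\
\lim_{k\to\infty}k^{-1}\sup\beta_r(f,\delta_k)&=n!\,\zeta_{r,n}\qquad(0\le r<n),\label{eq:W2}\\
\lim_{k\to\infty}k^{-1}\sup m^+(f,\delta_k)&=n!\,\zeta_n^+.\label{eq:W3}
\end{align}
If $M$ is a surface, then also
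\begin{equation}\label{eq:W4}
\lim_{k\to\infty}k^{-1}\sup m(f,\delta_k)=1.
\end{equation}
\end{thrm}

\begin{exm}
On any surface the largest number of deep \emph{positive} nodal domains is asymptotic to $\frac78k$. On any three-dimensional manifold the limit \eqref{eq:W2} for $r=0$ lies between $9/4$ and $5/2$. To compute it for a single manifold, a flat torus or a Euclidean ball for instance, is the same as to find the asymptotically largest number of components of a real algebraic surface in $\R P^3$.
\end{exm}

\begin{thrm}\label{thm:length}
There is $\kappa_n\in(0,\infty)$ such that for every $n$-dimensional $M$,
\[
\lim_{k\to\infty}k^{-1}\sup_{f\in\E_k(M)}\Phi(f)=\kappa_n .
\]
\end{thrm}

The functional $\Phi_1$ of \cite{PPS} differs from $\Phi$ by at most $2|f|_{C^0}=O(k^{1/2})$, so it obeys the same law.

All these results rest on the fact that a linear combination of eigenfunctions can be moved to any other manifold of the same dimension, with almost no increase of the index and almost no loss in the barcode.

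\begin{thrm}[Transplantation]\label{thm:trans}
Let $M$ and $M'$ have dimension $n$. For all large $k$ there are an integer $k'=k+O(k^{1-\gamma})$ and a linear map $f\mapsto f'$ sending $\E_k(M)$ into $\E_{k'}(M')$, with the following property. For every $A>0$ there is $C$ such that, for all $f\in\E_k(M)$,
\begin{align}
\nu^\eta(f)&\le\nu(f')+Ck^{1-\gamma}&&\text{for all counting functions $\nu$ and all $\eta\ge k^{-A}$},\label{eq:T1}\\
\beta_r(f,\delta)&\le\beta_r(f',\delta)+Ck^{1-\gamma}&&\text{for all $r$ and all $\delta\ge k^{-A}$}.\label{eq:T2}
\end{align}
\end{thrm}

We prove this in Section \ref{sec:trans}. In Section \ref{sec:MA} we transplant to the flat torus and count critical points there by means of the complex Monge--Amp\`ere operator, which gives Theorems \ref{thm:surf} and \ref{thm:bars}. In Section \ref{sec:weyl} we prove the Weyl laws. The upper bounds in \eqref{eq:W2} and \eqref{eq:W3} come from transplanting to $\R P^n$. The lower bounds come from placing an optimal number of copies of a given algebraic hypersurface in the torus. Section \ref{sec:aux} contains the proofs of two lemmas.

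\begin{rem}
Weyl laws with a universal constant are known for the nodal count of random linear combinations \cite{NS} and for the volume spectrum \cite{LMN}. Those proofs also cut the manifold into nearly Euclidean pieces. In our extremal problem the pieces must be put together again into a single function with nearly the same spectral cutoff.
\end{rem}

\begin{rem}
By \cite{BLS}, some lower bound on $\delta$ is necessary in Theorems \ref{thm:surf} and \ref{thm:bars}. We do not claim that the exponents $\gamma$, $1/50$ and $4/(n-1)$ are optimal, and we do not know the value of $\kappa_n$ for any $n\ge2$.
\end{rem}

\section{Transplantation of barcodes}\label{sec:trans}

\subsection{Three known estimates}
Let $\omega_n$ be the volume of the unit ball in $\R^n$. We use Weyl's law with remainder \cite[Section 17.5]{Ho}:
\begin{equation}\label{eq:weyl}
\#\{j:\lambda_j\le\mu^2\}=(2\pi)^{-n}\omega_n\Vol(M)\,\mu^n+O(\mu^{n-1}).
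\end{equation}
Next, let $\mu\ge1$ and let $f$ be a combination of eigenfunctions with eigenvalues at most $4\mu^2$. Elliptic regularity and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{eq:sob}
\|f\|_{W^{s,p}}\le C_{s,p}\,\mu^{s+n(\frac12-\frac1p)}\|f\|,\qquad s=0,1,\dots,\quad 2\le p\le\infty.
\end{equation}
Finally, for every smooth $f$, every $1\le p<\infty$ and every integer $s>n/p$,
\begin{equation}\label{eq:coarse}
\N_\delta(f)\le C_{s,p}\bigl(\|f\|_{W^{s,p}}/\delta\bigr)^{n/s}+b(M),\qquad\delta>0.
\end{equation}
This is \cite[Theorem 1.12]{BPPPSS}. It is stated there for the barcode of $|f|$, and we apply it to $f+|f|_{C^0}$, using the Sobolev embedding. With $s=2n$ and $p=2$, the three estimates show that
\begin{equation}\label{eq:short}
\int_0^\eta\N_\delta(f)\,d\delta\le C\eta^{1/2}k\qquad\text{for }f\in\E_k(M),\ 0<\eta\le1.
\end{equation}

\subsection{Pavings}\label{sub:pav}
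Rescale $M$ and $M'$ to unit volume. Fix smooth triangulations and use them to regard both manifolds as polyhedra. Let $\mu$ be large, and put
\[
\theta=\mu^{-1/4},\qquad Q=[0,\theta^2]^n,\qquad Q_0=[\theta^3,\theta^2-\theta^3]^n .
\]

\begin{defn}
A \emph{paving} of $M$ is a family of $J\ge(1-C\theta)\theta^{-2n}$ affine embeddings $\iota_a$ of $Q$ into the interiors of $n$-simplices, such that the sets $\iota_a(Q)$ have disjoint interiors and the coefficients of the pulled-back metrics $\iota_a^*g$ differ from the Euclidean ones by at most $C\theta$. Here $C$ is independent of $\mu$. The sets $\iota_a(Q_0)$ are the \emph{cores}, and $B$ denotes their union.
\end{defn}

The linear parts of the maps $\iota_a$ and their inverses are uniformly bounded. Hence the derivatives of any given order of the coefficients of $\iota_a^*g$ are uniformly bounded too.

Pavings exist. In affine coordinates on each $n$-simplex, take the cubes of a grid of mesh $\theta$ that lie in its interior. They cover all but $O(\theta)$ of the volume. In each of them freeze the metric at the centre, take a cubical grid of mesh $\theta^2$ for the frozen metric, and keep those of its cubes that lie in the larger cube. Again a fraction $O(\theta)$ of the volume is lost, and each remaining cube has volume $(1+O(\theta))\theta^{2n}$.

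Choose pavings $\iota_a$ of $M$ and $\iota_a'$ of $M'$, and discard some cubes so that both have the same $J$. Replace $\iota_a'(x)$ by $\iota_a'((1-C_0\theta)x)$ with a large constant $C_0$. The result is still a paving, and now the volume density on $Q$ pulled back by $\iota_a'$ is at most the one pulled back by $\iota_a$. Take a smooth function $0\le\chi\le1$ supported in the interior of $Q$, with $\chi=1$ on $Q_0$ and $|\partial^\alpha\chi|\le C_\alpha\theta^{-3|\alpha|}$. Define $T:C^\infty(M)\to C^\infty(M')$ by
\[
(Tf)\circ\iota_a'=\chi\cdot(f\circ\iota_a),\qquad Tf=0\ \text{ outside }\bigcup_a\iota_a'(Q).
\]
Then $\|Tf\|\le\|f\|$. Let $\Pi'$ be the orthogonal projection onto the span of the eigenfunctions of $M'$ with eigenvalues at most $(1+\mu^{-1/5})\mu^2$.

The first lemma says that $T$ barely raises the frequency.

\begin{lem}\label{lem:spec}
Let $A>0$ and let $\mu$ be sufficiently large. If $f$ is a combination of eigenfunctions of $M$ with eigenvalues at most $\mu^2$, then $|Tf-\Pi'Tf|_{C^0}\le\mu^{-A}\|f\|$.
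\end{lem}

The second says that the cores carry almost the whole barcode. Its last assertion is needed only for Theorem \ref{thm:length}.

\begin{lem}\label{lem:cut}
Let $A>0$, let $\mu$ be sufficiently large, and put $\eta=\mu^{-A}$. Let $f$ be a combination of eigenfunctions of $M$ with eigenvalues at most $4\mu^2$, with $\|f\|\le1$. Then every counting function satisfies
\[
\nu^\eta(f)\le\nu(f|_B)+C\mu^{n-1/5},\qquad \nu^\eta(f|_B)\le\nu(f)+C\mu^{n-1/5}.
\]
Moreover, for every covering $\pi:\widehat M\to M$ of finite degree $D$,
\[
D\,\nu^\eta(f|_B)\le\nu(f\circ\pi)+CD\mu^{n-1/5},
\]
with $C$ independent of the covering.
\end{lem}

Both lemmas are proved in Section \ref{sec:aux}.

\subsection{Proof of Theorem \ref{thm:trans}}
Take $\mu=\sqrt{\lambda_k(M)}$ and $f'=\Pi'Tf$, and let $k'$ be the rank of $\Pi'$. Then $\|f'\|\le\|f\|$. The volumes are equal, so \eqref{eq:weyl} gives $k\asymp\mu^n$ and $k'=k+O(\mu^{n-1/5})=k+O(k^{1-\gamma})$.

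It is enough to prove \eqref{eq:T1} for $k$ large in terms of $A$, because for bounded $k$ its left-hand side is bounded by \eqref{eq:coarse}. Apply the lemmas with the exponent $nA+1$ and put $\tau=\mu^{-nA-1}$, so that $3\tau\le k^{-A}$. The maps $\iota_a'\circ\iota_a^{-1}$ identify $B$ with the union $B'$ of the cores of $M'$, and they identify $f|_B$ with $Tf|_{B'}$. Using Lemma \ref{lem:cut} on $M$, then Lemma \ref{lem:spec} with \eqref{eq:stab}, and then Lemma \ref{lem:cut} on $M'$, we obtain
\[
\nu^{3\tau}(f)\le\nu^{2\tau}(f|_B)+Ck^{1-\gamma}\le\nu^\tau(f'|_{B'})+Ck^{1-\gamma}\le\nu(f')+2Ck^{1-\gamma}.
\]
This proves \eqref{eq:T1}.

Let $t\ne0$ be a regular value of $f$. Then $b_r(\{f\le t\})=\rho_r(f;t,t)$ and $b_r(\{f\ge t\})=\rho_r(-f;-t,-t)$. The Mayer--Vietoris sequence for these two sets gives
\begin{equation}\label{eq:level}
\bigl|b_r(f^{-1}(t))-\rho_r(f;t,t)-\rho_r(-f;-t,-t)\bigr|\le b(M),
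\end{equation}
and likewise for $f'$ on $M'$. Put $\eta=k^{-2A-2}$. A bar of length $\ell$ is counted by $\rho_r(f;t,t)$ but not by $\rho_r(f;t-\eta,t+\eta)$ for a set of $t$ of measure at most $\min(\ell,2\eta)$. Therefore, by \eqref{eq:short},
\[
\int_\R\bigl(\rho_r(f;t,t)-\rho_r(f;t-\eta,t+\eta)\bigr)dt\le\int_0^{2\eta}\N_s(f)\,ds\le Ck^{-A}\le C\delta.
\]
By \eqref{eq:T1}, $\rho_r(f;t-\eta,t+\eta)\le\rho_r(f';t,t)+Ck^{1-\gamma}$ for every $t$. The same two estimates hold for $-f$, whose transplant is $-f'$. Averaging over $|t|<\delta$ and using \eqref{eq:level} and Sard's theorem, we get \eqref{eq:T2}. \qed

\section{Barcodes and the Monge--Amp\`ere operator}\label{sec:MA}

\subsection{A bound on critical points of trigonometric polynomials}
Let $\T^n=\R^n/2\pi\Z^n$ with the flat metric. We say that a real trigonometric polynomial $\sum c_\xi e^{i\langle\xi,x\rangle}$ has \emph{frequency at most} $\mu$ if $c_\xi=0$ for $|\xi|>\mu$. By Kushnirenko's theorem \cite{Ku} it then has at most $n!\,\omega_n\mu^n$ nondegenerate critical points. The curvature of the sphere $|\xi|=\mu$ prevents this number from being attained robustly.

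\begin{prop}\label{prop:MA}
There is $c>0$, depending only on $n\ge2$, with the following property. Let $\mu\ge1$ be an integer, let $F$ have frequency at most $\mu$ and $\|F\|\le1$, and let $0<\delta\le1$. Then there is a Morse function $\widehat F$ on $\T^n$ with $|F-\widehat F|_{C^0}\le\delta$ and
\[
|\Crit(\widehat F)|\le\bigl(1-c\,\delta^{\frac4{n-1}}\bigr)\,n!\,\omega_n\mu^n .
\]
\end{prop}

Before proving the proposition we draw its consequences.

\subsection{Proof of Theorems \ref{thm:surf} and \ref{thm:bars}}
By \eqref{eq:coarse} and \eqref{eq:deep} we may assume that $k$ is large. Let $F$ be the transplant of $f$ to $\T^n$. It has frequency at most $\mu$ for an integer $\mu$ with $\omega_n\mu^n=k+O(k^{1-\gamma})$. Let $\widehat F$ be given by Proposition \ref{prop:MA} with $\delta/8$ in place of $\delta$. By \eqref{eq:T1} and \eqref{eq:stab},
\[
\N_\delta(f)\le\N_{\delta/2}(F)+Ck^{1-\gamma}\le\N_0(\widehat F)+Ck^{1-\gamma}.
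\]
Since $2\N_0(\widehat F)=|\Crit(\widehat F)|+2^n$, Theorem \ref{thm:bars} follows.

Now let $n=2$. By \eqref{eq:deep}, \eqref{eq:T1} and \eqref{eq:stab},
\[
m^\pm(f,\delta)\le\rho_0\bigl(\mp F;-\tfrac78\delta,-\tfrac14\delta\bigr)+Ck^{9/10}\le\rho_0\bigl(\mp\widehat F;-\tfrac34\delta,-\tfrac38\delta\bigr)+Ck^{9/10}.
\]
So $m(f,\delta)$ exceeds the number of local extrema of $\widehat F$ by at most $Ck^{9/10}$. The Euler characteristic of $\T^2$ is zero, hence exactly half of the critical points are extrema. This gives Theorem \ref{thm:surf}. \qed

\subsection{Proof of Proposition \ref{prop:MA}}
In this subsection constants depend only on $n$. It is classical that volumes of Newton polytopes can be read as Monge--Amp\`ere masses, see for example \cite{PR}. We compare with a potential whose slope is slightly \emph{smaller} than the frequency bound, and show that the error is smaller than the gain.

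Dilate the torus to $X=\R^n/2\pi\mu\Z^n$, so that the frequencies of $F$ satisfy $|\xi|\le1$. Extend $F$ holomorphically to $\C^n/2\pi\mu\Z^n=X\times\R^n$, with coordinates $z=x+iy$. We write $dd^c=\frac i\pi\partial\bar\partial$.

\medskip
\noindent\textbf{Step 1. A random perturbation.}
Put $\alpha=\delta/(2n)$. Let $a_j,b_j$, $1\le j\le n$, be independent and uniformly distributed in $[-1,1]$, and set
\[
\widehat F=F+\alpha\sum_j(a_j\sin z_j-b_j\cos z_j),\qquad
g_j=\partial_j\widehat F=\partial_jF+\alpha(a_j\cos z_j+b_j\sin z_j).
\]
On $X$ we have $|F-\widehat F|\le\delta$. The map $(x,a,b)\mapsto\nabla\widehat F(x)$ is a submersion, so $\widehat F$ is almost surely Morse. It suffices to bound the expectation $\mathbf E|\Crit(\widehat F)|$.

For $0<\tau\le1$ consider the smooth plurisubharmonic functions
\[
u_j=\tfrac12\,\mathbf E\log(|g_j|^2+\tau^2).
\]
The form $\sigma_\tau=\frac12dd^c\log(|w|^2+\tau^2)$ is a probability measure on $\C$ that concentrates at $0$ as $\tau\to0$. By independence,
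\[
dd^cu_1\wedge\dots\wedge dd^cu_n=\mathbf E\,(g_1^*\sigma_\tau\wedge\dots\wedge g_n^*\sigma_\tau).
\]
Near a nondegenerate real critical point the map $(g_1,\dots,g_n)$ is biholomorphic onto a neighbourhood of $0$. Hence Fatou's lemma gives
\begin{equation}\label{eq:fatou}
\mathbf E|\Crit(\widehat F)|\le\liminf_{\tau\to0}\int_{|y|<1}dd^cu_1\wedge\dots\wedge dd^cu_n .
\end{equation}
All estimates below are uniform in $\tau$.

Let $H$ be the $\C^{3n}$-valued function with components $\partial_jF$, $\cos z_j$, $\sin z_j$. Then $H=\sum_{|\xi|\le1}H_\xi e^{i\langle\xi,z\rangle}$ with $\sum|H_\xi|^2\le n+1$. We have
\begin{equation}\label{eq:ubounds}
\log\alpha-2\le u_j\le\log(2|H|).
\end{equation}
Indeed, $|\cos z_j|^2+|\sin z_j|^2\ge1$. So $|H|\ge1$, and together with $|g_j|^2\le3|H|^2$ this gives the upper bound. Also, one of $a_j,b_j$ enters $g_j$ with a coefficient of modulus at least $\alpha/\sqrt2$. We integrate in this variable first and use that $\frac12\int_{-1}^1\log|w-a|\,da\ge-1$ for all $w\in\C$. This gives the lower bound.

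\medskip
\noindent\textbf{Step 2. Comparison with a smaller slope.}
Let $R\ge1$ be a parameter, and define the plurisubharmonic function
\[
\psi=(1-1/R)\sqrt{1+|y|^2}+\log\alpha-5 .
\]
We have $(dd^c\psi)^n=n!\,(2\pi)^{-n}\det(\nabla_y^2\psi)\,dx\,dy$. The gradient image of $\psi$ is a ball of radius $1-1/R$, so
\begin{equation}\label{eq:mass}
\int(dd^c\psi)^n=(1-1/R)^n\,n!\,\omega_n\mu^n\le(1-1/R)\,n!\,\omega_n\mu^n .
\end{equation}
Fix a smooth convex function $\Gamma$ with $\Gamma(t)=0$ for $t\le-1$ and $\Gamma(t)=t$ for $t\ge1$. The regularized maxima $w_j=\psi+\Gamma(u_j-\psi)$ are smooth, and they are plurisubharmonic because $0\le\Gamma'\le1$ and $\Gamma''\ge0$. By \eqref{eq:ubounds}, $w_j=u_j$ for $|y|<1$. Since $0\le\Gamma(t)\le(t+1)_+$, we also get from \eqref{eq:ubounds}
\begin{equation}\label{eq:S}
0\le w_j-\psi\le\log_+S\quad\text{for }|y|\le5R,\qquad\text{where }S=C\delta^{-1}|H|e^{-|y|}.
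\end{equation}
Let $\chi=\chi_0(|y|/R)$, where $0\le\chi_0\le1$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Telescoping and integrating by parts, we see that the integral in \eqref{eq:fatou} is at most
\begin{equation}\label{eq:parts}
\int\chi\,dd^cw_1\wedge\dots\wedge dd^cw_n=\int\chi\,(dd^c\psi)^n+\sum_{j=1}^n\int\Theta_j,
\end{equation}
where
\[
\Theta_j=(w_j-\psi)\,dd^c\chi\wedge dd^cw_1\wedge\dots\wedge dd^cw_{j-1}\wedge(dd^c\psi)^{n-j}.
\]
The forms $\Theta_j$ are supported in $\{R\le|y|\le2R\}$. We claim that
\begin{equation}\label{eq:claim}
\sum_j\int|\Theta_j|\le C_1\delta^{-2}R^{-\frac{n+1}2}\,n!\,\omega_n\mu^n
\end{equation}
for some $C_1\ge1$. Given this, take $R=(2C_1\delta^{-2})^{2/(n-1)}$. Then \eqref{eq:fatou}, \eqref{eq:mass} and \eqref{eq:parts} yield $\mathbf E|\Crit(\widehat F)|\le(1-\frac1{2R})\,n!\,\omega_n\mu^n$, which proves the proposition.

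\medskip
\noindent\textbf{Step 3. An estimate on parabolic boxes.}
For a unit vector $e\in\R^n$ write $z=z_\parallel e+z_\perp$, with $z_\parallel\in\C$ and $z_\perp$ in the complexification of $e^\perp$. Decompose $x$ and $y$ in the same way. Put
\[
K_e=\{R/2\le y_\parallel\le2R,\ |y_\perp|\le\sqrt R\},\qquad K_e^*=\{R/4<y_\parallel<3R,\ |y_\perp|<2\sqrt R\}.
\]
On $K_e^*$ we have
\begin{equation}\label{eq:parab}
|y|\le5R,\qquad0\le|y|-y_\parallel\le\frac{|y_\perp|^2}{2y_\parallel}\le8 .
\end{equation}
Lift all functions and forms to $\C^n$. For $x_0\in\R^n$ consider the boxes
\begin{align*}
U&=x_0+\{|x_\parallel|\le R,\ |x_\perp|\le\sqrt R\}+iK_e,\\
U^*&=x_0+\{|x_\parallel|<2R,\ |x_\perp|<2\sqrt R\}+iK_e^* .
\end{align*}
In the holomorphic coordinates $\tilde z=((z-x_0)_\parallel/R,\,(z-x_0)_\perp/\sqrt R)$ they become a fixed compact set and a fixed open neighbourhood of it. Choose an open set $U'$, also fixed in these coordinates, with $U\subset U'\Subset U^*$. Put $s=\sup_{U'}S$.

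The Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{De} states that
\[
\int_Udd^cv_1\wedge\dots\wedge dd^cv_n\le C\prod_i\sup_{U'}|v_i|
\]
for smooth plurisubharmonic functions $v_i$ on $U'$. Both sides are unchanged when we pass to the coordinates $\tilde z$, so $C$ depends only on $n$. The function $\ell=(1-1/R)y_\parallel+\log\alpha$ is pluriharmonic. By \eqref{eq:parab} and \eqref{eq:S}, on $U'$ we have $|\psi-\ell|\le C$ and $|w_i-\ell|\le C+\log_+s$. Furthermore,
\[
\pm dd^c\chi\le CR^{-2}dd^c|z|^2\le C\,dd^c|\tilde z|^2 .
\]
Applying the inequality to $|\tilde z|^2$ and to the functions $w_i-\ell$ and $\psi-\ell$, we find
\[
\int_U|\Theta_j|\le C\,(\log_+s)(1+\log_+s)^{n-1}\le Cs^2 .
\]
By \eqref{eq:parab}, on $U^*$ the function $S$ is comparable to the modulus of the holomorphic map $\delta^{-1}He^{iz_\parallel}$. The real Jacobian of $z\mapsto\tilde z$ is $R^{-n-1}$. So the mean value inequality in the coordinates $\tilde z$ gives $s^2\le CR^{-n-1}\int_{U^*}S^2\,dx\,dy$. We now average over $x_0\in X$. The real parts of $U$ and $U^*$ have comparable volumes, so we obtain
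\begin{equation}\label{eq:box}
\int_{X\times K_e}|\Theta_j|\le CR^{-n-1}\int_{X\times K_e^*}S^2\,dx\,dy .
\end{equation}

\medskip
\noindent\textbf{Step 4. Summation over directions.}
Let $e$ run over a maximal $\frac1{2\sqrt R}$-separated subset of the unit sphere. The sets $K_e$ cover $\{R\le|y|\le2R\}$. A point of $K_e^*$ makes an angle at most $8/\sqrt R$ with $e$, so the sets $K_e^*$ have bounded overlap. By \eqref{eq:box} and Parseval's identity,
\[
\int|\Theta_j|\le C\delta^{-2}R^{-n-1}\mu^n\sum_\xi|H_\xi|^2\int_{|y|\le5R}e^{-2(|y|+\langle\xi,y\rangle)}\,dy .
\]
The last integral is convex in $\xi$, so its maximum over $|\xi|\le1$ is attained when $|\xi|=1$. In that case the mean of the integrand over the sphere $|y|=t$ is at most $Ct^{-(n-1)/2}$. The integral is therefore at most $CR^{(n+1)/2}$, and \eqref{eq:claim} follows. \qed

\section{Weyl laws for barcodes and level sets}\label{sec:weyl}

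\subsection{Upper bounds in Theorem \ref{thm:weyl}}
For \eqref{eq:W1} and \eqref{eq:W4} they are contained in Theorems \ref{thm:bars} and \ref{thm:surf}. For the other two, transplant $f\in\E_k(M)$ to the round $\R P^n$. For even $d$, the first $\binom{d+n}n$ eigenfunctions of $\R P^n$ span the space of functions $P(x)/|x|^d$ with $P$ homogeneous of degree $d$. Hence $f'=P/|x|^d$, where $d^n=(n!+o(1))k$. If $t$ is a regular value of $f'$, then $P-t|x|^d$ is nonsingular. So $\beta_r(f',\delta_k)\le h_r(d)$, and \eqref{eq:T2} gives the upper bound in \eqref{eq:W2}.

Similarly, take a regular value $t\in(\frac14\delta_k,\frac78\delta_k)$ of $f'$. By \eqref{eq:deep} and \eqref{eq:T1},
\[
m^+(f,\delta_k)-Ck^{1-\gamma}\le\rho_0\bigl(-f';-\tfrac78\delta_k,-\tfrac14\delta_k\bigr)\le b_0(\{f'\ge t\})\le h^+(d).
\]
This is the upper bound in \eqref{eq:W3}.

\subsection{Trigonometric systems with many real solutions}
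The lower bounds use the fact that Kushnirenko's bound for the ball is almost attained by real solutions.

\begin{lem}\label{lem:real}
For every $\varepsilon>0$ there are $R\ge1$ and trigonometric polynomials $G_1,\dots,G_n$ of frequency at most $R$ such that $G=(G_1,\dots,G_n):\T^n\to\R^n$ has $D\ge(1-\varepsilon)\,n!\,\omega_nR^n$ nondegenerate zeros.
\end{lem}

\begin{proof}
The support function $|y|$ of the unit ball is a constant multiple of $\int_{S^{n-1}}|\langle v,y\rangle|\,dv$. Approximate it by a finite sum $\sum|\langle v_i,y\rangle|$ with rational vectors $v_i$, and clear denominators. We obtain $v_i\in\Z^n$ and $R\ge1$ such that $K=\sum_i[-v_i,v_i]$ lies in the ball of radius $R$ and $\Vol K\ge(1-\varepsilon)\omega_nR^n$. The volume of this zonotope is given by \cite{Sh}
\[
\Vol K=2^n\sum_{i_1<\dots<i_n}|\det(v_{i_1},\dots,v_{i_n})| .
\]
Choose real numbers $\alpha_{ij}$ that, together with $\pi$, are linearly independent over $\mathbb Q$, and put
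\[
G_j(x)=\prod_i\cos(\langle v_i,x\rangle+\alpha_{ij}).
\]
The frequencies of $G_j$ lie in $K$. No $n+1$ of the cosine factors have a common zero, since an integer relation between their vectors would give a rational relation between their phases and $\pi$.

Take an ordered tuple $(i_1,\dots,i_n)$ for which the vectors $v_{i_j}$ are independent. The system $\cos(\langle v_{i_j},x\rangle+\alpha_{i_jj})=0$, $1\le j\le n$, has $2^n|\det(v_{i_1},\dots,v_{i_n})|$ solutions in $\T^n$. No other factor vanishes at these points. Hence they are nondegenerate zeros of $G$, and different tuples give different zeros. Their total number is $n!\Vol K$.
\end{proof}

\subsection{Lower bounds in Theorem \ref{thm:weyl}}\label{sub:lower}
Fix $\varepsilon$ and take $G$, $R$, $D$ from Lemma \ref{lem:real}. Let $\Omega\subset\R^n$ be a closed ball centred at $0$, so small that $G$ has $D$ smooth inverse branches over $\Omega$ with disjoint images. For a polynomial $p$ of degree at most $d$ on $\R^n$, put
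\[
F_l(x)=p(G(lx)),\qquad l=1,2,\dots
\]
The norm $\|F_l\|$ does not depend on $l$, and we always multiply $p$ by a positive constant to make it less than $1$. The frequency of $F_l$ is at most $ldR$, so $F_l\in\E_{k_l}(\T^n)$ with $k_l\sim\omega_n(ldR)^n$. The torus contains $Dl^n$ disjoint closed balls on each of which $F_l$ is a copy of $p|_\Omega$, and
\begin{equation}\label{eq:copies}
\lim_{l\to\infty}\frac{Dl^n}{k_l}\ge(1-\varepsilon)\frac{n!}{d^n}.
\end{equation}
We now choose $p$. Below, $\delta_0>0$ is sufficiently small and independent of $l$, and $C$ depends only on $n$.

\medskip
\noindent\textbf{Bars.} Let $p(y)$ be a multiple of $\sum_iT_d(y_i/a)$, where $T_d$ is the Chebyshev polynomial and $[-a,a]^n\subset\Omega$. It has $(d-1)^n$ nondegenerate critical points in $\Omega$. Add to $F_1$ a small generic combination of the functions $\cos x_j,\sin x_j$ to make it Morse, and redefine $F_l(x)=F_1(lx)$. Then $F_l$ is Morse and has at least $Dl^n(d-1)^n$ critical points. Its set of critical values does not depend on $l$, so all its bars are longer than $\delta_0$. Thus
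\begin{equation}\label{eq:L1}
\N_{\delta_0}(F_l)\ge\tfrac12Dl^n(d-1)^n .
\end{equation}

\medskip
\noindent\textbf{Level sets.} Let $P$ be nonsingular of even degree $d$, and let $Z=\{P=0\}\subset\R P^n$. Choose a hyperplane $W$ transverse to $Z$, and let $p$ be a positive multiple of the dehomogenization of $P$ in the chart $\R P^n\setminus W=\R^n$. After a homothety of this chart we may assume that the complement of $\Omega$ is as thin a neighbourhood of $W$ as we like. Then $Z$ is transverse to $\partial\Omega$, the set $Z\setminus\operatorname{int}\Omega$ is an interval bundle over $Z\cap W$, and $Z\cap\partial\Omega$ is a double cover of $Z\cap W$. By \cite{Mi} and the Gysin sequence, these two sets have total Betti number at most $Cd^{n-1}$. The Mayer--Vietoris sequence gives $b_r(Z\cap\Omega)\ge b_r(Z)-Cd^{n-1}$.

For $|t|\le\delta_0$, the manifold with boundary $\{p=t\}\cap\Omega$ is diffeomorphic to $Z\cap\Omega$. Let $Y$ be the union of our $Dl^n$ balls, and let $Z_t=F_l^{-1}(t)$ be a regular level. A second application of the Mayer--Vietoris sequence gives $b_r(Z_t)\ge b_r(Z_t\cap Y)-b_r(Z_t\cap\partial Y)$. Hence
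\begin{equation}\label{eq:L2}
\beta_r(F_l,\delta)\ge Dl^n\bigl(b_r(Z)-Cd^{n-1}\bigr)\qquad\text{for }0<\delta\le\delta_0 .
\end{equation}

\medskip
\noindent\textbf{Nodal domains.} Keep the same $P$ and $p$. The components of $\{\pm P\ge0\}$ are the closures of the components of $\{\pm P>0\}$, and at most $Cd^{n-1}$ of them meet $W$. We may assume that all the others lie in the interior of $\Omega$. Each of these contains a point where $\pm p>2\delta_0$. For a fixed sign they lie in distinct components of $\{\pm p\ge-2\delta_0\}\cap\Omega$, and those components avoid $\partial\Omega$. By \eqref{eq:rank},
\begin{equation}\label{eq:L3}
\rho_0(\mp F_l;-\delta_0,\delta_0)\ge Dl^n\bigl(b_0(\{\pm P>0\})-Cd^{n-1}\bigr).
\end{equation}

\medskip
It remains to transplant $F_l$ from $\T^n$ to $M$. Given a large $k$, let $l$ be the largest integer with $k_l'\le k$, where $k_l'$ comes from Theorem \ref{thm:trans}. Then $f=F_l'\in\E_k(M)$, and $k_l\sim k$ because $k_{l+1}/k_l\to1$. For large $k$ we have $k_l^{-A-1}\le\delta_k\le\delta_0/2$. So \eqref{eq:T1} with $\eta=\delta_0/4$, \eqref{eq:T2} and \eqref{eq:deep} give
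\begin{gather*}
\N_{\delta_k}(f)\ge\N_{\delta_0}(F_l)-o(k),\qquad \beta_r(f,\delta_k)\ge\beta_r(F_l,\delta_k)-o(k),\\
m^\pm(f,\delta_k)\ge\rho_0(\mp F_l;-\delta_0,\delta_0)-o(k).
\end{gather*}
Combine this with \eqref{eq:copies}--\eqref{eq:L3}, choosing $P$ to realize $h_r(d)$ or $h^+(d)$. Let first $k\to\infty$, then $d\to\infty$ along a sequence realizing the upper limit in Subsection \ref{sub:hilbert}, and finally $\varepsilon\to0$. We obtain the lower bounds in \eqref{eq:W1}, \eqref{eq:W2} and \eqref{eq:W3}.

Finally, $b_0(\{P>0\})+b_0(\{P<0\})\ge b_0(Z)-1$ by the Mayer--Vietoris sequence. Adding the estimates for the two signs gives
\begin{equation}\label{eq:both}
\liminf_{k\to\infty}k^{-1}\sup m(f,\delta_k)\ge n!\,\zeta_{0,n}.
\end{equation}
For $n=2$ the right-hand side is $1$. This proves \eqref{eq:W4} and completes the proof of Theorem \ref{thm:weyl}. \qed

\begin{rem}
For $n=3$ the right-hand side of \eqref{eq:both} is at least $9/4$. So the restriction to surfaces in Corollary \ref{cor:CH} cannot be dropped.
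\end{rem}

\subsection{Proof of Theorem \ref{thm:length}}
We have $\Phi(f)=\int_0^\infty(\N_\delta(f)-b(M))\,d\delta$, with a non-negative integrand. Put $\Lambda=k^{\gamma/2}$. Apply \eqref{eq:coarse} and \eqref{eq:sob} with $s=n-1$ and $p>2$. For $f\in\E_k(M)$ this gives
\[
\N_\delta(f)-b(M)\le C_p\,\delta^{-\frac n{n-1}}k^{1+\varepsilon(p)},\qquad\varepsilon(p)\to0\ \text{ as }p\to2 .
\]
If $p$ is close to $2$, the integral over $\delta>\Lambda$ is therefore $o(k)$. Together with \eqref{eq:short} this shows that, uniformly in $f\in\E_k(M)$,
\begin{equation}\label{eq:trunc}
\Phi(f)=\int_{1/k}^\Lambda\N_\delta(f)\,d\delta+o(k).
\end{equation}

Write $a_k(M)=k^{-1}\sup_{\E_k(M)}\Phi$, and let $M'$ be any manifold of dimension $n$. Fix a large $k$ and $f\in\E_k(M)$. The transplant $F$ of $f$ to $\T^n$ has frequency at most $R$, where $\omega_nR^n=k+o(k)$. Put $F_l(x)=F(lx)$, and let $f_l$ be the transplant of $F_l$ to $M'$. Then $f_l\in\E_{j_l}(M')$, where $j_l\sim\omega_n(lR)^n$ as $l\to\infty$.

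We use \eqref{eq:T1} for both transplantations. In between we use the first and the last inequality of Lemma \ref{lem:cut}, for $F$ and the covering $x\mapsto lx$ of degree $l^n$. In all four steps we take $\eta\le1/(8k)$. The result is
\[
\N_\delta(f_l)\ge l^n\bigl(\N_{\delta+1/k}(f)-Ck^{1-\gamma}\bigr)\qquad\text{for all }\delta>0,\ l\ge1,
\]
with $C$ independent of $k$ and $l$. Integrating over $0<\delta<\Lambda$ and using \eqref{eq:trunc}, we get $\Phi(f_l)\ge l^n(\Phi(f)-o(k))$, where $o(k)$ is independent of $l$ and $f$. Now let $l\to\infty$. Since $j_{l+1}/j_l\to1$,
\[
\liminf_{j\to\infty}a_j(M')\ge\frac{\Phi(f)-o(k)}{k+o(k)} .
\]
Hence $\liminf a_j(M')\ge\limsup a_k(M)$ for every pair $M,M'$. So the limit $\kappa_n\in[0,\infty]$ exists and is the same for all manifolds of dimension $n$.

It is positive by \eqref{eq:L1}. For $n=2$ it is finite by \cite[Theorem 1.4.1]{PPS}, which gives $\Phi(f)\le Ck$ on $\E_k(\T^2)$. For $n\ge3$ we may take $s=n-1$ and $p=2$ in \eqref{eq:coarse}. This bounds the integral over $\delta>1$ by $Ck$, and \eqref{eq:short} does the same for $\delta<1$, as in \cite{BPPPSS}. \qed

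\section{Proofs of the auxiliary lemmas}\label{sec:aux}

\subsection{Proof of Lemma \ref{lem:spec}}
We iterate the spectral gap argument of Davis and Kahan \cite{DK}. Put $h=\mu^{-1}=\theta^4$ and $\varepsilon=\mu^{-1/5}=\theta^{4/5}$. Let $L=h^2\Delta_M$ and $L'=h^2\Delta_{M'}$. Let $\Pi$ be the spectral projection of $L$ for $[0,1]$, and recall that $\Pi'$ is that of $L'$ for $[0,1+\varepsilon]$. Define operators $C^\infty(M)\to C^\infty(M')$ by
\[
T_0=T,\qquad T_{j+1}=L'T_j-T_jL .
\]
Through $\iota_a$ and $\iota_a'$, we view $L$, $L'$ and $T_j$ as differential operators on $Q$, one for each $a$. The coefficients of $T_j$ are supported in the support of the cutoff $\chi$ from Subsection \ref{sub:pav}.

Let $\mathcal D$ be the class of families of operators $\sum c_\alpha(x)(h\partial)^\alpha$ on $Q$, of bounded order, such that $|\partial^\beta c_\alpha|\le C_\beta\theta^{-3|\beta|}$ for all $\beta$, uniformly in $\mu$ and $a$. Each time $h\partial$ falls on a coefficient, we gain a factor $h\theta^{-3}=\theta$. Hence $\mathcal D$ is an algebra and $[\mathcal D,\mathcal D]\subset\theta\mathcal D$. It contains $\chi$, $L$ and $L'$. The two metrics on $Q$ differ by $O(\theta)$ and have bounded derivatives, so $L'-L\in\theta\mathcal D$. From
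\[
T_{j+1}=[L,T_j]+(L'-L)T_j
\]
we get $T_j\in\theta^j\mathcal D$ by induction.

The cubes have disjoint interiors, so \eqref{eq:sob} with $p=2$ implies that the operators
\[
Y_j=(1-\Pi')(L')^nT_j\Pi:L^2(M)\to L^2(M')
\]
satisfy $\|Y_j\|\le C_j\theta^j$. Functions in the range of $T_j\Pi$ are smooth and supported away from $\partial M'$, so they belong to the domain of every power of $L'$. Therefore $Y_{j+1}=L'Y_j-Y_jL\Pi$. We have $L'\ge1+\varepsilon$ on the range of $1-\Pi'$, and $\|L\Pi\|\le1$. It follows that
\[
\|Y_{j+1}\|\ge(1+\varepsilon)\|Y_j\|-\|Y_j\|=\varepsilon\|Y_j\| .
\]
Thus $\|Y_0\|\le C_j(\theta/\varepsilon)^j=C_j\mu^{-j/20}$ for every $j$. For $v=(1-\Pi')Tf$, elliptic regularity and the Sobolev embedding give
\[
|v|_{C^0}\le C(\|\Delta^nv\|+\|v\|)\le C\mu^{2n}\|(L')^nv\|=C\mu^{2n}\|Y_0f\|\le C_j\mu^{2n-j/20}\|f\| .
\]
It remains to take $j>20(2n+A)$. \qed

\subsection{Counting functions and exact sequences}
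Call a persistence module \emph{finite} if it is a finite direct sum of interval modules of the form $[a,b)$ with $-\infty<a<b\le\infty$. These are the finitely presented modules, and kernels and images of morphisms between them are again finite. The number $|V|$ of bars of a finite module $V$ is its minimal number of generators. It does not increase on passing to a finite submodule or quotient \cite[Section 4]{BL}.

The following is a variant of the subadditivity theorem of \cite{BPPPSS}, with no loss in the threshold.

\begin{lem}\label{lem:exact}
If $U\to V\to W$ is an exact sequence of finite modules, then every counting function satisfies
\[
\nu(V)\le\nu(U)+|W|,\qquad\nu(V)\le|U|+\nu(W).
\]
\end{lem}

\begin{proof}
We have $\N_\delta(V)=|S_\delta V|$, where $S_\delta V\subset V$ is the submodule given by $(S_\delta V)_t=\operatorname{im}(V_{t-\delta}\to V_t)$. The other counting functions are ranks of maps $V_{s'}\to V_t$, with $s'$ slightly smaller than $s$. Neither kind increases on passing to submodules or quotients. So we may replace $U$ by its image in $V$ and $W$ by the image of $V$, and assume that $0\to U\to V\to W\to0$ is exact.

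For ranks, both inequalities now follow from linear algebra, since $\dim W_{s'}\le|W|$ and $\dim U_t\le|U|$. For $\N_\delta$, lift generators of $W$ to $V$ and let $V'$ be the submodule they generate. Then $S_\delta V=S_\delta U+S_\delta V'$ is generated by $\N_\delta(U)+|W|$ elements. This is the first inequality. The map $S_\delta V\to S_\delta W$ is onto and its kernel is a submodule of $U$. This gives the second.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cut}}
As in \cite{Yo,BPPPSS}, we approximate $f$ by polynomials on small pieces. Put $q=\lceil\mu^{1+1/(20n)}\rceil$. The edgewise subdivision \cite{EG} cuts each $n$-simplex of the triangulation of $M$ into $q^n$ \emph{small simplices}, compatibly along faces. After dilation by $q$ they belong to a finite list of shapes that does not depend on $q$.

Let $\tilde f$ be the Lagrange interpolant of $f$ of degree $s$ on this subdivision. It is continuous on $M$ and polynomial on each small simplex. By Taylor's formula and \eqref{eq:sob},
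\[
|f-\tilde f|_{C^0}\le C_sq^{-s-1}\mu^{s+1+n/2}\le C_s\mu^{\frac n2-\frac{s+1}{20n}} .
\]
Fix $s=s(n,A)$ so that this is at most $\eta/2$ for large $\mu$. By \eqref{eq:stab}, the first two inequalities of the lemma will follow once we show that, for every counting function,
\begin{equation}\label{eq:spline}
|\nu(\tilde f)-\nu(\tilde f|_B)|\le C\mu^{n-1/5}.
\end{equation}

Let $\sigma_1,\dots,\sigma_N$ be the closed small $n$-simplices that are not contained in $B$. Their diameters are $O(1/q)=o(\theta^3)$. Hence each of them meets at most one core, and none of them meets the sets $\iota_a([2\theta^3,\theta^2-2\theta^3]^n)$. These sets cover all but $O(\theta)$ of the volume, so
\[
N\le C\theta q^n\le C\mu^{n+\frac1{20}-\frac14}=C\mu^{n-1/5}.
\]
Put $X_0=B$, $X_j=X_{j-1}\cup\sigma_j$ and $Y_j=X_{j-1}\cap\sigma_j$. Then $X_N=M$.

For a compact semialgebraic subset $X$ of the polyhedron $M$, let $V(X)$ be the persistence module $t\mapsto H_*(X\cap\{\tilde f\le t\})$. It is finite. Indeed, by Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR} it changes at finitely many $t$. It is continuous from the right because singular and \v Cech homology agree on compact semialgebraic sets.

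We claim that
\begin{equation}\label{eq:hardt}
|V(\sigma_j)|+|V(Y_j)|\le C(n,s).
\end{equation}
The set $Y_j$ is the union of some faces of $\sigma_j$ and of the intersection of $\sigma_j$ with at most one parallelepiped. On $\sigma_j$ the function $\tilde f$ is a polynomial of degree at most $s$. So the pairs $(\sigma_j,\tilde f)$ and $(Y_j,\tilde f)$ belong to finitely many semialgebraic families that depend only on $n$ and $s$. Apply Hardt's theorem to the map that sends a parameter and a point to that parameter and the value of the polynomial. It shows that in each pair the function is a locally trivial fibration over the complement of a bounded number of values. Bars can start only at these values. Applied to the family of sublevel sets, the same theorem bounds their Betti numbers, and hence the number of bars starting at each value. This proves \eqref{eq:hardt}.

The Mayer--Vietoris sequence holds for compact semialgebraic sets and is natural in $t$. Summing over degrees, we get an exact sequence
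\[
V(Y_j)\to V(X_{j-1})\oplus V(\sigma_j)\to V(X_j)\to V(Y_j),
\]
in which the last arrow lowers the degree by one. Apply Lemma \ref{lem:exact} at the two middle terms, using only their part of degree $r$ if $\nu=\rho_r(\,\cdot\,;s,t)$. Together with \eqref{eq:hardt} this gives
\[
|\nu(\tilde f|_{X_j})-\nu(\tilde f|_{X_{j-1}})|\le|V(\sigma_j)|+|V(Y_j)|\le C .
\]
Summing over $j$ proves \eqref{eq:spline}.

For a covering $\pi$ of degree $D$, pull back the subdivision and $\tilde f$. The cores are simply connected, so $\pi^{-1}(B)$ consists of $D$ disjoint copies of $B$, and there are $DN$ small simplices to attach. The same argument gives $|\nu(\tilde f\circ\pi)-D\nu(\tilde f|_B)|\le CD\mu^{n-1/5}$. By \eqref{eq:stab}, this implies the last inequality of the lemma. \qed

\end{document}
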